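\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Super-exponential convergence on the attractor]{Super-exponential convergence on the attractor and non-existence of inertial manifolds: The 2D Navier--Stokes equations with a time-periodic force}
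\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every viscosity and every period we construct a time-periodic force, of any prescribed finite smoothness, for which the 2D Navier--Stokes equations on the torus have a periodic solution and a homoclinic solution that approaches it at least as fast as $e^{-ct^3}$. Both lie on the global attractor of the period map. Consequently this attractor is contained in no finite-dimensional Lipschitz manifold, and the equations have no inertial manifold. The same solutions show that the error of nonlinear nudging, at a fixed resolution, can decay super-exponentially for all time.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Data assimilation for a dissipative system rests on the idea that its small scales are enslaved to its large scales. For the Navier--Stokes equations on the two-dimensional torus,
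\begin{equation}\label{NSE}
u_t+u\cdot\nabla u-\nu\Delta u+\nabla p=f,\qquad \nabla\cdot u=0,
\end{equation}
a weak form of this idea is classical: finitely many Fourier modes determine the long-time behavior \cite{FP}. The algorithm of Azouani, Olson and Titi \cite{AOT} exploits this to recover $u$ exponentially fast from coarse observations $I_hu$. Following computations of Larios and Pei \cite{LP}, Carlson, Larios and Titi \cite{CLT} analyzed the nonlinear variant
\begin{equation}\label{nudge}
v_t+v\cdot\nabla v-\nu\Delta v+\nabla\tilde p=f+\big(\mu\|I_h(u-v)\|^{-\gamma}+\beta\big)I_h(u-v),\qquad \nabla\cdot v=0,
\end{equation}
where $0<\gamma<1$ and the feedback is zero when $I_h(u-v)=0$. They obtained double-exponential decay of the error down to a threshold set by $h$, and exponential decay afterwards. They also argued heuristically that the unobserved scales prevent anything faster.

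Behind this barrier lies a question about \eqref{NSE} itself: can two different solutions approach each other faster than every exponential? On the attractor, the question is tied to the strong form of enslavement, the inertial manifold of Foias, Sell and Temam \cite{FST}. On such a manifold the flow is a Lipschitz ordinary differential equation, whose solutions merge at most exponentially. Whether \eqref{NSE} has an inertial manifold has been open since the 1980s; see \cite{KZ2} for the failure of an early approach and \cite{Guo} for the hyperviscous equations.

We settle both questions for time-periodic forces, for which the period map is an autonomous dynamical system with a compact attractor. We construct such a force, a periodic solution $u$, and a solution $v\ne u$ with
\[
\|v(t)-u(t)\|_{H^1}\le Ce^{ct}\quad(t\le0),\qquad \|v(t)-u(t)\|_{H^1}\le Ce^{-ct^3}\quad(t\ge0)
\]
(Theorem \ref{main}). This excludes inertial manifolds of every dimension, with no assumption of smoothness or normal hyperbolicity (Corollary \ref{noIM}). It also shows that the return to merely exponential decay in \eqref{nudge} is not universal (Corollary \ref{nudgecor}). The force is of class $C^n$ for any prescribed $n$. We do not obtain $C^\infty$, and the case of a time-independent force remains open.

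The closest earlier results are those of Eden, Kalantarov and Zelik \cite{EKZ}, for abstract parabolic equations, and of Kostianko and Zelik \cite{KZ1}, for a system of eight one-dimensional reaction--diffusion--advection equations. We use their obstruction, namely two trajectories on the attractor that merge super-exponentially. They build a periodic linear equation for which Floquet theory fails and then design a nonlinearity to realize it, whereas here the nonlinearity is given. Spectral obstructions to normally hyperbolic manifolds appear in \cite{MSS}. The production of super-exponential decay by moving a solution from mode to mode goes back to Meshkov \cite{Mes}. Rowan \cite{Row} carried it out for passive scalars with non-periodic velocities, bounded on $\T^2$, Lipschitz on $\T^3$ and smooth on $\T^4$. Two devices below also occur in his work: seeding a slower mode and waiting for it to dominate, and using differences of diffusion rates to solve a linear control problem.

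In our construction $v-u$ is concentrated, at the start of each period, on a pair of modes $\pm(0,R)$, and one period raises $R$ by $3$. This is possible because a fixed shear flow lowers the decay rate of the mode $(R,b\sqrt R)$ by a multiple of $R$, so that an exponentially small seed overtakes the old mode. There are two main difficulties. First, the small pulses that plant the seeds and remove the errors of one period act in every other period too, so infinitely many control problems must be solved with one control. Second, $v$ must exist and stay bounded for all negative times. We arrange this with an unstable Kolmogorov flow, whose nonlinear self-interaction produces the first mode of the cascade.

Section \ref{secPre} fixes notation and states two lemmas on shear flows. Section \ref{secZone} solves the simultaneous control problem. Section \ref{secPass} describes one period and follows solutions through its shear phases. Section \ref{secConv} proves the main results, and Section \ref{secEnd} concludes. The two lemmas are proved in the Appendix.

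\section{Preliminaries}\label{secPre}
\noindent
Let $\T^2=(\R/2\pi\Z)^2$, with coordinates $(x,y)$. Let $\|\cdot\|$ be the $L^2$ norm and $H$ the space of mean-free, divergence-free $L^2$ vector fields. If $f$ is continuous and $T$-periodic, the time-$T$ map of \eqref{NSE} on $H$ has a compact global attractor $\cA$. It consists of the values at $t=0$ of the solutions that are bounded on $\R$ \cite{CV}.

\begin{definition}
An \emph{inertial manifold} is a closed subset of $H$ that is locally a Lipschitz graph over a finite-dimensional subspace, is positively invariant under the period map, and attracts bounded sets exponentially. It necessarily contains $\cA$.
\end{definition}

We work with $\nu=1$ and rescale at the end. Any sufficiently regular $u=\nabla^\perp\phi=(-\phi_y,\phi_x)$ solves \eqref{NSE} if $f$ is defined as the Leray projection of $u_t+u\cdot\nabla u-\Delta u$. Then $v$ is a solution with the same force if and only if $\alpha\theta=\operatorname{curl}(v-u)$ satisfies
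\begin{equation}\label{eq}
\theta_t-\Delta\theta+\cL_\phi\theta+\alpha\cB(\theta,\theta)=0 .
\end{equation}
Here $\alpha\neq0$ is a normalization, equal to $1$ unless specified, and
\[
\cL_\phi\theta=\{\phi,\theta\}-\{\Delta\phi,\Delta^{-1}\theta\},\qquad \cB(\theta,\theta')=\{\Delta^{-1}\theta,\theta'\},\qquad \{g,h\}=g_xh_y-g_yh_x .
\]
The operator $\Delta^{-1}$ annihilates constants. \emph{Linear solutions} are those with $\alpha=0$. We take $\phi$ and $\theta$ real and even, so their Fourier coefficients are real and even. Write $e_k=e^{i(k_1x+k_2y)}$, $c_k=e_k+e_{-k}$ and $p\times k=p_1k_2-p_2k_1$. Then
\begin{equation}\label{J}
\begin{gathered}
\cL_{e_p}e_k=J(p,k)e_{p+k},\qquad J(p,k)=-(p\times k)\Big(1-\frac{|p|^2}{|k|^2}\Big),\\
\cB(e_k,e_{k'})=\frac{k\times k'}{|k|^2}\,e_{k+k'} .
\end{gathered}
\end{equation}

We use the following standard facts freely (cf.\ \cite{CF}). For $\phi\in C^6$, the solution map of \eqref{eq} over a bounded time interval is smooth near $0\in L^2$ and depends continuously on $\phi$. It takes values in $H^1$, and in every $H^l$ if $\phi$ vanishes during the last unit of time. In particular it has the form $S+Q$, with $S$ linear and
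\begin{equation}\label{Q}
\|Q(\theta)-Q(\theta')\|\le C(\|\theta\|+\|\theta'\|)\|\theta-\theta'\|
\end{equation}
for small data. Inserting an interval of any length on which $\phi=0$ does not spoil these bounds. Throughout, $\chi\ge0$ is a fixed nonzero function in $C_c^\infty(0,1)$.

A shear flow $u=(U(y,t),0)$ preserves each \emph{column} $k_1=r$. On column $0$, linear solutions solve the heat equation. For $r\ge1$, the function $e^{irx}g(y,t)$ is a linear solution if
\begin{equation}\label{column}
g_t+r^2g+\cH g=0,\qquad \cH=-\partial_y^2+irU+irU_{yy}(r^2-\partial_y^2)^{-1}.
\end{equation}
Let $W$ be the space of functions on $\T\times\R$ with continuous Fourier coefficients and $\|g\|_W=\sum_n\sup_t|g_n(t)|<\infty$.

\begin{lemma}\label{shear}
There is an absolute constant $C_0$ with the following property. Let $U=\sum_iU_i(t)\sin(n_iy)$ be a finite sum, where the $U_i$ are smooth and supported in compact intervals at mutual distance at least $4$. Let $A\ge\sum_ie^{2n_i}(1+\sup|U_i|)$, and let $r\ge1$ and
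\[
M\ge M_*(r):=\big\lceil C_0(\sqrt{Ar}+A)\big\rceil
\]
be integers. Then there is a real function $q(t)$, vanishing at distance $\ge2$ from these intervals, with $|q|\le16A^2r^2/M^2\le Ar$, such that the operators
\[
\cD_\pm=\partial_t+\cH-\big(M^2+q\pm\tfrac14\big)
\]
have right inverses on $W$ of norm at most $C_0e^{\sqrt{Ar}}$. Both $q$ and the inverses depend continuously on the $U_i$.

If $U=U_1(t)\sin y$ with $0\le U_1\le a$, $|U_1'|\le2a$, $a\ge1$ and $A=e^2(1+a)$, then $q\le-a^2r^2/(10M^2)$ wherever $U_1=a$.
\end{lemma}

Let $\chi_L$ be a smooth function equal to $1$ on an interval of length $L$, with fixed monotone ramps of unit length on both sides and $|\chi_L'|\le2$.

\begin{lemma}\label{kolm}
There is an absolute constant $A_0\ge1$ with the following property. For an integer $R_0\ge1$ put
\[
N=5R_0,\qquad \kappa_*=(3R_0,0),\qquad \Omega=A_0N^2/2 .
\]
Let $U=A_0N\chi_L(t)\sin(Ny)$, with support $[0,L+2]$ in time. The linear propagator over a time $t$ has norm at most $Ce^{\Omega t}$ on $L^2$. There is $\omega\in[0.51\,\Omega,\Omega]$ such that the linear solution $\theta^*$ starting from $c_{\kappa_*}$ has spectrum in $\{\pm3R_0\}\times N\Z$ and satisfies
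\[
\|\theta^*(t)\|\le C\theta^*_{\kappa_*}(t),\qquad C^{-1}e^{\omega t}\le\theta^*_{\kappa_*}(t)\le Ce^{\omega t}\qquad(0\le t\le L+2).
\]
The constants and $\omega$ are independent of $L$.
\end{lemma}

\section{Simultaneous Control of the Resonant Modes}\label{secZone}
\noindent
A \emph{zone} is a unit time interval, here $[0,1]$, in which one small stream function steers infinitely many solutions. Each of them is close to a multiple of $c_\kappa$ for its own wave vector $\kappa=(R,m)$, called its \emph{carrier}. Fix an integer $s\ge14$ and a number $K\ge1$. We allow two types of families of carriers.
\begin{itemize}
\item[(A)] $\kappa_j=(R_j,0)$ with distinct positive integers $R_j$. Here $\iota\in(0,\frac12]$ is arbitrary.
\item[(B)] $\kappa_j=(R_j,\lfloor b\sqrt{R_j}\rfloor)$ with $R_j=R_0+3j$ and $b\ge1$. Here $\iota=1/(4b)$, and $R_0$ is large depending on $b$ and $K$.
\end{itemize}
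In this section constants may depend on $s,K,\iota$ and the family, but not on $j$. For a carrier $\kappa$ put
\[
\lambda=|\kappa|^2,\qquad \sigma(k)=|k|^2-\lambda,\qquad \br p=1+|p_1|^{1/2}+|p_2|,\qquad w(k)=\min_\pm\br{k\pm\kappa}.
\]
A pair of modes $\pm k$ is \emph{near} if a member with $k\cdot\kappa\ge0$ has $|k_2-m|<\iota\sqrt R$. It is \emph{controlled} if it is not near and $|\sigma(k)|\le KR$. All other modes except $\pm\kappa$ are \emph{free}. The \emph{core} consists of the free modes $\pm(R,m+l)$ with $0<|l|<\iota\sqrt R$. Since $|k_1^2-R^2|\ge2R-1$ when $|k_1|\ne R$, the choice of $\iota$ gives
\begin{equation}\label{gaps}
\begin{gathered}
|\sigma|\ge R/2\ \text{ on free modes outside the core},\qquad w^2/4\le|\sigma|\le CR\ \text{ on the core},\\
w\ge c\sqrt R\ \text{ and }\ |k|\simeq R\ \text{ on controlled modes}.
\end{gathered}
\end{equation}
Let $\rho(\pm\kappa)=1$, let $\rho=w^{s+2}$ on the core, and let $\rho=Rw^s$ elsewhere. Put $\|E\|_X=\sup_k\rho(k)|E_k|$. Let $X=X_\kappa$ be the space of real, even, mean-free $E$ with $E_\kappa=0$ and finite norm. We split $E=E^c+E^++E^-$ into its controlled part and its free parts with $\sigma>0$ and $\sigma<0$, and split $X$ accordingly.

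Continuity will always refer to convergence of each Fourier coefficient, for each $j$. In this topology the unit ball of $X$ is compact and embeds continuously in $L^2$.

\begin{proposition}\label{zone}
In case \emph{(A)} fix $p^0\in\Z^2$ with $p_1^0\ne0$ and let $\phi^0=\mu\chi(t)c_{p^0}$. In case \emph{(B)} let $\phi^0=0$. There is $\varepsilon_0>0$ such that the following holds for $\varepsilon\le\varepsilon_0$. Suppose that $|\mu|\le\varepsilon$ and that for every $j$ we are given
\[
E_j^c,\ E_j^+,\ F_j^c,\ F_j^-\in X_{\kappa_j}\ \text{ of norm at most }\varepsilon,\qquad |\alpha_j|\le\varepsilon R_j^{-s-1}.
\]
Then there is one stream function $\phi=\phi^0+\phi^1$ with $\phi_p\in C_c^\infty(0,1)$ and
\begin{equation}\label{phibound}
|\partial_t^i\phi_p|\le C_i\,\varepsilon\,|p|^{i-1}\br p^{-s-1}\qquad(i\ge0),
\end{equation}
and there are $E_j^-,F_j^+$ of norm at most $C\varepsilon$ and $\Lambda_j\in[e^{-\lambda_j-1},1]$, such that for every $j$ equation \eqref{eq} with $\alpha=\alpha_j$ carries
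\[
\theta(0)=c_{\kappa_j}+E_j\qquad\text{to}\qquad\theta(1)=\Lambda_j(c_{\kappa_j}+F_j).
\]
All these objects depend continuously on the data. In case \emph{(A)} the frequencies of $\phi^1$ satisfy $|p_1|\ge\min_jR_j$.
\end{proposition}

Since $|p|\le\br p^2$ and $\sum\br p^{-4}<\infty$, the bound \eqref{phibound} shows that $\phi$, extended by zero, is of class $C^l$ whenever $2l+1\le s$.

\begin{proof}
\emph{Step 1: the frequencies of the control.} From each pair controlled for $\kappa_j$ choose one member $k$ with $k\cdot\kappa_j\ge0$. Put $p=k+\kappa_j$ and call $(j,p)$ \emph{primary}. Let $P$ be the set of all the resulting vectors $\pm p$. We claim that
\begin{equation}\label{primary}
|p|\simeq R_j,\qquad|J(p,-\kappa_j)|\ge c|p|\br p\qquad\text{if $(j,p)$ is primary.}
\end{equation}
We have $|p|^2\ge|k|^2+\lambda$, so $|p|\simeq R$ and $|p|^2/\lambda-1\ge c$. It remains to bound
\[
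p\times\kappa=(k_1-R)m-(k_2-m)R .
\]
As $k$ is not near, $|k_2-m|\ge c(\sqrt R+|k_2|)\ge c\br p$. This suffices in case (A). In case (B), the conditions $|\sigma|\le KR$ and $k\cdot\kappa\ge0$ give $|k_1-R|\le C(1+|k_2|)$, with $C$ depending only on $b$ and $K$. So the first term is negligible for large $R_0$, and \eqref{primary} follows.

In case (A), primary frequencies have $p_1\ge R_j$, so $|p_2|\le Cp_1$. In case (B) they have $|p_2|\le2p_1$, because $k\cdot\kappa\ge0$ and $|k|/|\kappa|$ is close to $1$. Moreover, in case (B) consecutive carriers differ by $(3,0)$ or $(3,1)$. Hence, for every $p\in P\cup\{\pm p^0\}$,
\begin{equation}\label{sep}
|p\cdot\kappa_j|\ge c|p|R_j\ \text{ for all }j,\qquad\text{and the numbers }\pm p\cdot\kappa_j\text{ are $c|p|$-separated.}
\end{equation}
There is also $c_0>0$ such that, for these $p$,
\begin{equation}\label{c0}
p-\kappa_j\text{ controlled for }\kappa_j\quad\Longrightarrow\quad c_0R_j<|p|\le CR_j,\quad w_j(p-\kappa_j)\simeq\br p .
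\end{equation}
Indeed, if $|p|\le c_0R_j$ with $c_0$ small, then $|\sigma(p-\kappa_j)|\ge c|p|R_j$ by \eqref{sep}. A controlled mode then has $|p|\le C$. So $c\sqrt{R_j}\le\br p\le C$ by \eqref{gaps}, which contradicts $1\le c_0R_j$ for small $c_0$. The last assertion follows from $w\le\br p\le w+\br{2\kappa}$ and \eqref{gaps}.

\emph{Step 2: estimates for one carrier.} Let $\phi$ have spectrum in $P\cup\{\pm p^0\}$ and satisfy \eqref{phibound}. Let $\phi^\flat$ be its part with $|p|\le c_0R$, and write $\cL_\phi=\{\phi^\flat,\cdot\}+\cL'$. Put
\[
|z|_w=\sup_kw(k)^s|z_k|,\qquad |G|_*=\sup_k\frac{w(k)^s|G_k|}{1+|\sigma(k)|/R}.
\]
Since $w(k)\le\br p+w(k-p)$, the functions with $\sup\br p^s|g_p|<\infty$ form an algebra that acts boundedly, by multiplication, in the norm $|\cdot|_w$. We claim that
\begin{equation}\label{three}
\begin{gathered}
|\{\phi^\flat,z\}|_*\le C\varepsilon R|z|_w,\qquad|\cB(z,z')|_*\le CR^{s+1}|z|_w|z'|_w,\\
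|\cL'z|_*\le C\varepsilon|z|_w .
\end{gathered}
\end{equation}
The first two bounds follow from the divergence form of the brackets, the inequality $|k|\le CR(1+|\sigma|/R)$, and $w(k'+k'')\le C\sqrt R\,(w(k')+w(k''))$.

For the third, let $k=p+k'$ and $w'=w(k')$. The coefficient of $\phi_pz_{k'}$ in $(\cL'z)_k$ is at most
\[
|p\times k'|\Big(\mathbf 1_{|p|>c_0R}+\frac{|p|^2}{|k'|^2}\Big).
\]
We show that this is at most
\begin{equation}\label{coef}
C|p|\br p\,(1+|\sigma(k)|/R)\,\min(\br p,w')^{10}.
\end{equation}
If $\br p\le w'$, bound the first term by $|p||k|$ with $R\le C\br p^2$, and bound the second by $|p|^3\le|p|\br p^4$. If $w'<\br p$, use that $k'$ lies within $w'^2$ of $\pm\kappa$ and that $|p\times\kappa|\le C(R+|p|)\br p$. This gives
\[
|p\times k'|\le Cw'^2(R+|p|)\br p,\qquad|k'|\ge\frac R{2w'^2},\qquad|p|^2\le Cw'^4(R^2+|\sigma(k)|).
\]
Considering $|p|\le R$ and $|p|>R$ separately, we obtain \eqref{coef} again. Now sum over $p$, using \eqref{phibound} and $s-10\ge4$. This proves \eqref{three}.

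\emph{Step 3: reformulation.} The transport by $\phi^\flat$ acts on $c_\kappa$ with strength $\varepsilon R$, which is not small. We remove it by a multiplicative change of unknown, a device also used for advection terms in \cite{KZ1}. Define $g$ by
\[
g_p=\frac{p\times\kappa}{2\,p\cdot\kappa}\,\phi_p^\flat,\qquad\text{so that}\qquad\mathbf d=\nabla^\perp\phi^\flat-2\nabla g\ \text{ is orthogonal to }\kappa .
\]
By \eqref{sep}, $|g_p|+|\partial_tg_p|/|p|\le C\varepsilon|p|^{-2}\br p^{-s}$. Hence $g$, $\mathbf d$ and
\[
V_1=g_t-\Delta g,\qquad V_2=\{\phi^\flat,g\}-|\nabla g|^2
\]
have size $O(\varepsilon)$ in the algebra of Step 2, and $V_2$ has size $O(\varepsilon^2)$. With $D=\partial_t-\Delta-\lambda$,
\[
(D+\{\phi^\flat,\cdot\})(e^g\Xi)=e^g\big(D\Xi+\mathbf d\cdot\nabla\Xi+(V_1+V_2)\Xi\big).
\]
We seek the solution in the form
\[
\theta=e^{-\lambda t+\int_0^t\beta}\,\vartheta,\qquad\vartheta=e^g(c_\kappa+\xi)+z .
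\]
Here $\beta=\beta(t)$ is a scalar, $\xi$ has spectrum in the core, and $z$ vanishes on the core and at $\pm\kappa$. At $t=0,1$ we have $g=0$, so $\vartheta=c_\kappa+\xi+z$ there. Equation \eqref{eq} becomes
\begin{equation}\label{lin}
D(\xi+z)+\beta c_\kappa+V_1c_\kappa+\cL'c_\kappa=G,
\end{equation}
where
\begin{equation}\label{G}
\begin{aligned}
-G={}&(e^g-1)(D\xi+V_1c_\kappa)+e^g\big(\mathbf d\cdot\nabla\xi+(V_1+V_2)\xi+V_2c_\kappa\big)\\
&+(\cL'+\beta)(\vartheta-c_\kappa)+\{\phi^\flat,z\}+\alpha e^{-\lambda t+\int_0^t\beta}\cB(\vartheta,\vartheta).
\end{aligned}
\end{equation}

\emph{Step 4: the linear problem.} Let a family $G=(G^j)$, continuous in time, be given with $\sup_{j,t}|G^j|_*\le\varepsilon$. We solve \eqref{lin} for all $j$, with the prescribed data.

By \eqref{c0}, $\phi^\flat$ does not contribute to the controlled modes of \eqref{lin}. These read
\[
z_k'+\sigma(k)z_k+J(\kappa+k,-\kappa)\phi_{\kappa+k}+J(\kappa-k,-\kappa)\phi_{\kappa-k}=G_k .
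\]
Absorb the known terms containing $\phi^0$ into $G_k$. Write $z_k=z_{j,\kappa_j+k}+z_{j,\kappa_j-k}$, where
\begin{equation}\label{sub}
z_{j,p}'+(|p|^2-2p\cdot\kappa_j)z_{j,p}+J(p,-\kappa_j)\phi^1_p=
\begin{cases}G^j_{p-\kappa_j}&\text{if $(j,p)$ is primary,}\\0&\text{otherwise.}\end{cases}
\end{equation}
The data at $t=0,1$ are assigned to the primary term. For $p\notin P$ we set $\phi^1_p=0$ and $z_{j,p}=0$.

For a pair $\pm p\in P$, the equations \eqref{sub} that contain $\phi^1_p=\phi^1_{-p}$ form a system with one scalar control. By \eqref{sep} and \eqref{c0}, its rates are $O(|p|)$ and $c|p|$-separated, so their number is bounded. All its coupling constants are $O(|p|\br p)$.

Divide $[0,1]$ into $\lceil|p|\rceil$ equal intervals, and require every $z_{j,\pm p}$ to vanish at the interior division points. On each interval, rescaled to $[0,1]$, this prescribes the moments $\int e^{\tau_it}\phi^1_p\,dt$, for bounded and uniformly separated exponents $\tau_i$. The prescribed moment is zero unless the equation is primary. The function $\prod_{i'\ne i}(\partial_t+\tau_{i'})\chi$ has $i$-th moment bounded away from zero, and its other moments vanish. Combining these functions and using \eqref{primary} and \eqref{c0}, we obtain $\phi^1_p$ satisfying \eqref{phibound}, with $|z_{j,p}|\le C\varepsilon|p|^{-1}\br p^{-s}$.

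Now $\phi$ is known, and $|V_1c_\kappa+\cL'c_\kappa|_*\le C\varepsilon$ by Steps 2 and 3. The $\kappa$-component of \eqref{lin} defines $\beta$. We integrate the free modes forward from $E^+$ if $\sigma>0$, and backward from $F^-$ if $\sigma<0$. The mode $k=0$ is integrated backward from $0$. By \eqref{gaps},
\begin{equation}\label{linbound}
|\beta|+|D\xi|_w+\|\xi\|_X+R|z|_w\le C\varepsilon .
\end{equation}
The solution is linear in $G$ and the data.

\emph{Step 5: contraction.} Insert this solution into \eqref{G}. Since $\mathbf d\perp\kappa$, the derivative in $\mathbf d\cdot\nabla\xi$ costs only a factor $|l|$ on the mode $\pm(R,m+l)$, and $\|\xi\|_X$ controls this factor. Also $\cB(c_\kappa,c_\kappa)=0$. So by \eqref{three} and \eqref{linbound}, every term of \eqref{G} is at least bilinear in quantities of size $O(\varepsilon)$, counting $\alpha R^{s+1}$ as one of them. The new $G$ therefore has norm at most $C\varepsilon^2$, and it depends on the old one with Lipschitz constant $C\varepsilon$.

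The fixed point gives the required solutions, with $\Lambda=e^{-\lambda+\int_0^1\beta}$. Their means vanish, since they are conserved and vanish at $t=1$. Each Picard iterate is continuous in the data by dominated convergence, and the iterates converge uniformly. This gives the continuity.
\end{proof}

\section{Passage through the Shear Flows}\label{secPass}
\noindent
One period consists of six consecutive pieces:
\[
\text{zone I},\quad\text{passage 1},\quad\text{zone II},\quad\text{passage 2},\quad\text{zone III},\quad\text{passage 3}.
\]
Let $b$ be a large even integer. For $j\ge0$ put
\[
R_j=R_0+3j,\qquad R_j'=R_j+4-b^2/2,\qquad\kappa_j=(0,R_j),\qquad\kappa_j'=\big(R_j',\lfloor b\sqrt{R_j'}\rfloor\big).
\]
Then $|\kappa_j'|^2=R_j^2+8R_j+O(\sqrt{R_j})$.

Zones I and II are of type (A), rotated by a right angle, with parameters $K_A,\iota_A$. Zone I has the carriers $\kappa_j$ for $j\ge1$, an extra carrier $\kappa_\circ=(0,1)$, and $\phi^0=0$. Zone II has the carriers $\kappa_j$ for $j\ge0$, and $\phi^0=\mu\chi\,c_{(3R_0,1)}$. Zone III is of type (B), with carriers $\kappa_j'$ and parameter $K_B$.

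In the passages $u$ is a shear flow, which vanishes during the first and the last $T_0+3$ units of time.
\begin{itemize}
\item \emph{Passage 1} starts with the pulse $A_0N\chi_L\sin(Ny)$ of Lemma \ref{kolm}. Let $t_1$ be the time $T_0$ after its end. Then come the \emph{mixers} $a_n\chi(t-t_1-5n)\sin(ny)$ for $1\le n\le R_0$, where $a_{R_0}=\bar a\le1$ and $|a_n|\le\bar a$. The passage ends at time $t_1+T_2$.
\item \emph{Passage 2} contains the single pulse $12b\,\chi_{T_1}\sin y$ and has length $T_1+2T_0+8$.
\item \emph{Passage 3} has $u=0$ and length $C_*L$, where $C_*=60A_0$.
\end{itemize}
The parameters are chosen in the order
\begin{equation}\label{order}
s,\quad b,\quad K_B,\quad R_0,\quad K_A,\quad\iota_A,\quad\bar a,\quad\mu,\quad\eta,\quad T_0,\quad T_1,\quad\bar\alpha_0,\quad T_2,\quad L .
\end{equation}
The numbers $\iota_A,\bar a,\mu,\eta,\bar\alpha_0$ are small and the others are large, each depending on those before it. In particular, we take $b$ so large that $M_*(r)\le(b-1)\sqrt r$ in passage 2 for all large $r$. We take $R_0$ so large that
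\begin{equation}\label{margin}
2\omega-\Omega\ge0.02\,\Omega\ge6C_* .
\end{equation}

A \emph{leg} is a zone, with one of its carriers other than $\kappa_\circ$, together with the following passage. We number the legs $i=0,1,2,\dots$ in the order
\[
(\mathrm{II},\kappa_0),\ (\mathrm{III},\kappa_0'),\ (\mathrm I,\kappa_1),\ (\mathrm{II},\kappa_1),\ (\mathrm{III},\kappa_1'),\ \dots
\]
Fix a leg, and let $R=R_j$ be its radius. Let $\kappa,X$ be its carrier and space, and let $\kappa',X'$ be those of the next leg. Let $[0,\tau]$ be its passage and $S$ the linear propagator over it. We measure decay against the reference rate
\[
\lambda=R^2\ \text{ in passage 1},\qquad\lambda=R^2-2R\ \text{ in passage 2},\qquad\lambda=R^2+7R+\tfrac12\ \text{ in passage 3}.
\]

\begin{lemma}\label{linpass}
For $h\in X^+$ and $\ell\in X'^-$ of norm at most $1$ there is a state $Z$, continuous in $h$, $\ell$ and the $a_n$, with
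\[
\|Z-c_\kappa-h\|_X+\|e^{\lambda\tau}SZ-c_{\kappa'}-\ell\|_{X'}\le\eta .
\]
The same holds in passage 1 for $\kappa=\kappa'=\kappa_\circ$, with $R=1$ and $\ell=0$. In that case $Z_{\kappa_\circ}=1$, and the linear solution starting from $Z$ is bounded in $L^2$ throughout the passage, independently of $T_2$ and $L$.
\end{lemma}

\begin{proof}
We attach a \emph{forward} solution to every mode $k=(r,n)$ of $X^+$. After multiplication by $e^{\lambda t}$, it starts near $e_k$ and ends near $0$. We attach a \emph{backward} solution to every mode of $X'^-$, which starts near $0$ and ends near $e_k$. In passages 2 and 3 we also count $\pm\kappa$ as forward and $\pm\kappa'$ as backward. In passage 1, $e^{-\lambda t}c_\kappa$ is itself a solution. The state $Z$ is the corresponding linear combination. By evenness we may assume $r\ge0$. The equation has real Fourier coefficients, so we may replace the coefficients of each solution by their real parts.

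Put $\tilde\sigma=|k|^2-\lambda$. If $r=0$, or in passage 3, we use $e^{-|k|^2t}e_k$. In these cases $\tilde\sigma\ge R/2$ for forward modes and $\tilde\sigma\le-R/2$ for backward modes. Assume now that $r\ge1$ and that we are in passage 1 or 2.

\emph{Construction.} Let $\chi_-$ fall from $1$ to $0$ on $[T_0,T_0+1]$, and let $\chi_+(t)=\chi_-(\tau-t)$. For a forward mode with $|n|\ge M_*(r)$, apply Lemma \ref{shear} with $M=|n|$ and take
\[
g=\chi_-e^{-|k|^2t}e^{iny}-e^{-\int_0^t(r^2+M^2+q-\frac14)}\,\cD_-^{-1}\big[\chi_-'e^{-t/4}e^{iny}\big].
\]
For a backward mode, let $M=\max(|n|,M_*(r))$ and take
\[
g=\chi_+e^{|k|^2(\tau-t)}e^{iny}-e^{\int_t^\tau(r^2+M^2+q+\frac14)}\,\cD_+^{-1}\big[\chi_+'e^{-(M^2-n^2+\frac14)(\tau-t)}e^{iny}\big].
\]
Both functions solve \eqref{column}. For a forward mode with $|n|<M_*(r)$, take the solution starting from $e_k$ and set $M=0$. Its $L^2$ norm decays at rate at least $r^2-A$.

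The functions $\cD_\pm^{-1}[\,\cdot\,]$ are bounded on $\R$ and solve a diagonal equation for $t\le T_0$ and for $t\ge\tau-T_0$. So they contain only growing modes on the first half-line and only decaying modes on the second. Consider the \emph{home end}, which is $t=0$ for forward and $t=\tau$ for backward solutions. There the coefficient of $g-e^{iny}$ at frequency $n'$ is at most
\begin{equation}\label{home}
Ce^{\sqrt{Ar}}\,e^{-|n'^2-n^2|T_0}.
\end{equation}
It vanishes unless $|n'|\ne|n|$ and $n_*:=\max(|n|,|n'|)\ge M_*(r)$.

Let $d=r^2$ if $k$ is a core mode in passage 1, and let $d=\max(|\tilde\sigma|,R)$ otherwise. We claim that at the other end the coefficient at frequency $n'$, normalized by $e^{\pm\lambda\tau}$, is at most
\begin{equation}\label{away}
Ce^{\sqrt{Ar}}\,e^{-cdT_0-|n'^2-M^2|T_0}.
\end{equation}
It suffices to show that the integral over the passage of $r^2+M^2+q\mp\frac14-\lambda$ is at least $cdT_0$ for forward modes and at most $-cdT_0$ for backward modes. When $M=0$ the integrand is replaced by $r^2-A-\lambda$. There are four cases.

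(i) Let $k$ lie outside the window $|\sigma|\le KR$ of its zone. Then $\tilde\sigma$ has the required sign and $|\tilde\sigma|\ge KR/2$. Since $r\le2R+|\tilde\sigma|^{1/2}$, the choice of $K_B$ and $K_A$ gives $M_*^2+3Ar\le|\tilde\sigma|/2$. So the integrand differs from $\tilde\sigma$ by at most $|\tilde\sigma|/2$.

(ii) Let $k$ be a forward mode of passage 2 inside the window. It is near, so $r<\sqrt R$, while $\tilde\sigma\ge2R$. We conclude as in (i), since $R_0$ is large.

(iii) Let $k$ be a mode of passage 1 inside the window. Then $1\le r<\iota_A\sqrt R$, so $R>\iota_A^{-2}$. For small $\iota_A$ this gives $|n|\ge R/2\ge M_*$ and $|q|\le\frac14$. As $|\tilde\sigma|\ge1$, the integrand again differs from $\tilde\sigma$ by at most $|\tilde\sigma|/2$. Moreover $|\tilde\sigma|\ge d/2$ by \eqref{gaps}.

(iv) Let $k$ be a backward mode of passage 2 inside the window. Then $r=R+O(1)$ and $|n-b\sqrt{R'_j}|\le\sqrt{R'_j}/(4b)+1$, so $M=n$. The last part of Lemma \ref{shear} gives $q\le-14R$ for a time $T_1$. Since $\tilde\sigma\le10R+O(\sqrt R)$, the integrand is at most $-3R$ during that time. It is $O(R)$ during the remaining time $2T_0+8$, and $d\simeq R$. A large $T_1$ proves the claim.

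\emph{Summation.} In \eqref{home} we have $\sqrt{Ar}\le n_*\le|n'^2-n^2|$ and $\rho(r,n')\le Cn_*^{s+2}\rho(k)$. For a core mode or a carrier, the last bound uses $R\le Cn^2$.

In \eqref{away} we have $r\le Cd$. If $k$ is not a core mode of passage 1, the weight of $(r,n')$ is at most
\[
C(R+r+|n'|)^{s+2}\le C(d+|n'^2-M^2|)^{s+2}.
\]
For a core mode $(r,\pm R)$ of passage 1 the same bound holds if $|n'|\ne R$, and the weight equals $\rho(k)$ if $|n'|=R$.

In a given column each value of $\tilde\sigma$ occurs at most twice. Hence, for fixed $(r,n')$, the weighted errors have a sum over $n$ that tends to zero as $T_0\to\infty$, uniformly in $r$, $n'$ and the leg. The pure exponentials are summed in the same way. This proves the estimate.

For $\kappa_\circ$ only column $0$ and case (i) occur. The solution is a heat flow until time $T_0+1$. After that, the formula for $g$ bounds the contribution of $k$ by $Ce^{\sqrt{Ar}-dT_0/2}$, which is summable.
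\end{proof}

Define bounds for the amplitudes by
\begin{equation}\label{abar}
\bar\alpha_{i+1}=\bar\alpha_i\,e^{-R^2\tau/2},
\end{equation}
where $R$ and $\tau$ belong to leg $i$. For small $\bar\alpha_0$ we have $\bar\alpha_i\le\eta R^{-s-1}$ on every leg.

\begin{lemma}\label{pass}
Let $h,\ell$ be as in Lemma \ref{linpass}, for leg $i$, and let $|\alpha|\le\bar\alpha_i$. Then \eqref{eq} has a solution on the passage that carries $c_\kappa+F$ to $\Lambda(c_{\kappa'}+E)$, where $F\in X$, $E\in X'$ and
\[
\|F-h\|_X+\|E-\ell\|_{X'}\le C\eta,\qquad0<\Lambda\le e^{-R^2\tau/2}.
\]
The constant $C$ is absolute, and $E,F,\Lambda$ are continuous in $h$, $\ell$, $\alpha$ and the $a_n$.
\end{lemma}

\begin{proof}
Divide $Z$ by $Z_\kappa=1+O(\eta)$. It suffices to find a nonlinear solution that differs from the linear one by at most $\eta$ at both ends, in the norms of Lemma \ref{linpass}. We then divide the final state by its $\kappa'$-coefficient.

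In passages 1 and 2 we keep the initial state. In passage 1, Duhamel's formula over unit time steps, \eqref{Q} and Lemma \ref{kolm} bound the final deviation in $H^{s+2}$ by $C|\alpha|e^{2\Omega L}$, with $C$ independent of $L$ and $j$. In the required norm it is at most $CR^{s+2}|\alpha|e^{2\Omega L+R^2\tau}$. Here $\tau-L$ is independent of $L$, and $2\Omega=25A_0R_0^2$. The preceding passage 3 gives $\bar\alpha_i\le e^{-30A_0R_{j-1}^2L}$. So the deviation is at most $\eta$ for large $L$, uniformly in $j$.

In passage 2 the corresponding bound is $CR^{s+2}|\alpha|e^{R^2\tau}$. It is small by the choice of $\bar\alpha_0$ if $j=0$, and by the choice of $L$ if $j\ge1$.

In passage 3, write the solution as $e^{-\lambda t}(\vartheta+z)$, where $e^{-\lambda t}\vartheta$ is the linear solution. Solve
\[
z_k'+(|k|^2-\lambda)z_k=-\alpha e^{-\lambda t}\,\cB(\vartheta+z,\vartheta+z)_k
\]
forward from $z_k(0)=0$ if $|k|^2>\lambda$, and backward from $z_k(\tau)=0$ otherwise. Use the norm $\sum_k\sup_t|z_k|$, in which $\vartheta$ is bounded. The coefficients of $\cB$ are at most $|k|$, and $|k|\le CR\,\big||k|^2-\lambda\big|$. So a contraction gives $z$ of norm at most $CR|\alpha|$.

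The function $z(0)$ contains only modes with $|k|^2<\lambda$. Smoothing over the last unit of time bounds $z(\tau)$ in $H^{s+2}$ by $Ce^{\lambda}R|\alpha|$. Both errors are small, because $\bar\alpha_i\le\bar\alpha_0e^{-R^2T_0/2}$.
\end{proof}

\section{Convergence}\label{secConv}

\begin{theorem}\label{main}
Let $\nu>0$, $T>0$ and $n\in\mathbb N$. There is a $T$-periodic, mean-free, divergence-free force $f\in C^n(\T^2\times\R)$ for which \eqref{NSE} has a $T$-periodic solution $u$ and a solution $v$ on $\R$ with the following properties. For every $t$ we have $v(t)\ne u(t)$. For some $c,C>0$,
\[
\|v(t)-u(t)\|_{H^1}\le Ce^{ct}\quad(t\le0),\qquad\|v(t)-u(t)\|_{H^1}\le Ce^{-ct^3}\quad(t\ge0).
\]
Moreover,
\begin{equation}\label{weak}
\frac{v(jT)-u(0)}{\|v(jT)-u(0)\|}\rightharpoonup0\quad\text{in }H\quad\text{as }j\to\infty .
\end{equation}
For every sufficiently large integer $Q_0$, one can take $f,u,v$ to be $2\pi/Q_0$-periodic in both space variables.
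\end{theorem}

Sections \ref{secZone} and \ref{secPass} provide the forward half of $v$. The backward half will leave $u$ along a Floquet vector, which is amplified by the Kolmogorov flow and stored in the mode $\kappa_\circ$ for the rest of the period.

For $h_\circ$ in the unit ball of $X_{\kappa_\circ}^+$, let $Z$ be given by Lemma \ref{linpass}, and put
\[
Y=Z+\mu c_{\kappa_*}.
\]
The mode $\kappa_*$ is controlled for $\kappa_\circ$, since $K_A$ is large. Let $\theta^*$ be the linear solution in passage 1 that starts from $c_{\kappa_*}$. By Lemma \ref{kolm} and the waiting time before $t_1$,
\begin{equation}\label{estar}
e^*:=\theta^*(t_1)/\theta^*_{\kappa_*}(t_1)=c_{\kappa_*}+O(e^{-T_0}).
\end{equation}
Set
\[
\delta=e^{-4R_0^2T_2},\qquad\delta_0=\frac{\delta}{\mu\,\theta^*_{\kappa_*}(t_1)} .
\]
Then $\delta_0\simeq\delta e^{-\omega L}$, with constants independent of $T_2$ and $L$.

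\begin{lemma}\label{exit}
Let $|\delta'|\le\delta_0$ and $\|\zeta\|\le\delta'^2e^{3C_*L}$. Let $\theta$ solve \eqref{eq} in passage 1, starting from $\delta'Y+\zeta$. At time $t_1$ it differs from the linear solution starting from $\delta'Y$ by at most
\begin{equation}\label{dev}
C\big(e^{\Omega L}\|\zeta\|+\delta'^2e^{2\omega L}\big).
\end{equation}
If $\delta'=\delta_0$, then at the end of the passage, in $H^{s+2}$,
\begin{equation}\label{meanflow}
\theta=\delta^2\sum_{n=1}^{R_0}B_ne^{-n^2T_2}c_{(0,n)}+O\big(\delta^2e^{-(R_0^2+1)T_2}\big),\qquad|B_n+\beta_na_n|\le\beta_n\bar a/4 .
\end{equation}
Here the $\beta_n>0$ depend only on $R_0$, and the constants are independent of $T_2$ and $L$.
\end{lemma}

\begin{proof}
The first part is a perturbation argument of the kind used by Grenier \cite{Gre}. The linear solution starting from $\delta'Y$ is $O(|\delta'|e^{\omega t})$. Let $z$ be the deviation from it. Suppose that $\|z\|\le|\delta'|e^{\omega t}$ up to some time. Then Duhamel's formula over unit steps, \eqref{Q} and $2\omega>\Omega$ give
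\[
\|z(t)\|\le C\big(e^{\Omega t}\|\zeta\|+\delta'^2e^{2\omega t}\big).
\]
For $t\le t_1$ this improves the assumed bound, because $\delta$ is small and $\delta_0e^{(3C_*+\Omega-\omega)L}\to0$ by \eqref{margin}. This proves \eqref{dev}.

Now let $\delta'=\delta_0$. Let $z^\circ$ be the corresponding deviation for the initial state $\delta_0\mu c_{\kappa_*}$. It has spectrum in $3R_0\Z\times N\Z$, and $\|z^\circ(t_1)\|\le C\delta^2$. The two linear solutions differ by $O(\delta_0)$. So $D_t=e^{-\Omega t}\|z(t)-z^\circ(t)\|$ satisfies
\[
D_t\le C\|\zeta\|+C\sum_{0\le i<t}\delta_0e^{\omega i}\big(\delta_0e^{-\Omega i}+D_i\big).
\]
As $\sum_{i<t_1}\delta_0e^{\omega i}\le C$, Gr\"onwall's inequality gives $D_{t_1}\le C(\|\zeta\|+L\delta_0^2)$. By \eqref{margin},
\[
\theta(t_1)=\delta e^*+z^\circ(t_1)+o(1)\qquad\text{as }L\to\infty .
\]
Since $L$ is chosen last, the term $o(1)$ may be ignored.

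Measure time from $t_1$. We have $\theta=\delta\theta^{(1)}+\delta^2\theta^{(2)}+\theta^\circ+O(\delta^3)$, uniformly in time. Here $\theta^{(1)}$ and $\theta^\circ$ are the linear solutions starting from $e^*$ and $z^\circ(t_1)$, and $\theta^{(2)}$ is the linear response to $-\cB(\theta^{(1)},\theta^{(1)})$. With $r=3R_0$, the sizes of $\theta^{(1)}$ and $\delta^{-2}\theta^\circ$ are $O(e^{-r^2t})$. The function $\theta^{(2)}$ lives in the columns $0,\pm2r$, and its source is $O(e^{-2r^2t})$. By the choice of $\delta$, this gives the expansion \eqref{meanflow} with
\[
B_n=-\int_0^\infty e^{n^2t}\,\cB(\theta^{(1)},\theta^{(1)})_{(0,n)}\,dt .
\]

To compute $B_n$, use \eqref{estar} and expand to first order in the mixers. Up to $O(\bar a^2+e^{-T_0})$, formula \eqref{J} gives $\theta^{(1)}_{(r,0)}=e^{-r^2t}$ and $\theta^{(1)}_{(r,\pm n)}=\mp a_ng_n(t)$, where
\[
g_n'+(r^2+n^2)g_n=\frac r2\Big(1-\frac{n^2}{r^2}\Big)\chi(t-5n)e^{-r^2t},\qquad g_n(0)=0 .
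\]
Thus $g_n\ge0$ and $g_n\not\equiv0$. To the same order,
\[
\cB(\theta^{(1)},\theta^{(1)})_{(0,n)}=2rn\Big(\frac1{r^2}-\frac1{r^2+n^2}\Big)a_n\,g_n(t)\,e^{-r^2t}.
\]
Hence $B_n=-\beta_na_n+O(\bar a^2+e^{-T_0})$ with $\beta_n>0$. The choice of $\bar a$ and $T_0$ completes the proof.
\end{proof}

\begin{lemma}\label{return}
Suppose that zones II and III contain stream functions given by Proposition \ref{zone} with $\varepsilon=\mu$. Then the linear solution that starts from $Y$ in passage 1 reaches the next zone I in the state
\[
\Lambda_*(c_{\kappa_\circ}+E_\circ),\qquad\|E_\circ\|_X\le C\mu,\qquad|\Lambda_*|\simeq e^{(\omega-C_*)L}.
\]
The constant $C$ is independent of $\mu$ and of all later parameters, and the constants in $\simeq$ are independent of $L$.
\end{lemma}

\begin{proof}
The mixers change $\theta^*$ by a relative error $O(\bar a)$, and $\kappa_*$ is the slowest mode of its column. The contribution of $Z$ stays bounded. So for large $T_2$ and $L$, the solution enters zone II as a multiple, of size $\simeq e^{\omega L}$, of $c_{\kappa_*}+O(\mu^2)$ in $L^2$.

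In zone II we expand to first order in $\phi=O(\mu)$. The frequencies of $\phi^1$ have $|p_2|\ge R_0$, so only $\phi^0$ couples $\pm\kappa_*$ to the modes with $|k|=1$. We have $J((3R_0,1),-\kappa_*)=1/(3R_0)$. Hence at the exit the coefficient of $(0,1)$ is $c'\mu+O(\mu^2)$ with $c'\ne0$, the coefficient of $(1,0)$ is $O(\mu^2)$, and the rest is $O(1)$. After a further time $T_0$, the state is a multiple of $c_{\kappa_\circ}+O(\mu)$.

In passage 2, $\cL_\phi\theta=\{\phi,(1+\Delta^{-1})\theta\}$. This operator conserves $\sum_k(1-|k|^{-2})|\theta_k|^2$ and annihilates the modes with $|k|=1$. So the modes with $|k|>1$ decay like $e^{-2t}$, and the propagator is $O(e^{-t})$ uniformly in $T_0$ and $T_1$. Since $e^{-t}c_{\kappa_\circ}$ is a solution, the relative error remains $O(\mu)$.

Zone III adds a relative error $O(\mu)$. Passage 3 multiplies the modes with $|k|=1$ by $e^{-C_*L}$, and it damps and smooths the others.
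\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $s\ge\max(14,2n+7)$. Then $\phi\in C^{n+3}$ with absolutely convergent differentiated Fourier series, and so $f\in C^n$. We match all the pieces by the Schauder--Tychonoff theorem. The unknowns are:
\begin{itemize}
\item $h_i\in X_i^+$ and $\ell_{i+1}\in X_{i+1}^-$ for $i\ge0$, and $h_\circ\in X^+_{\kappa_\circ}$, all in the unit balls;
\item amplitudes $\alpha_i$ $(i\ge1)$ and $\alpha_i'$ $(i\ge0)$ in $[-\bar\alpha_i,\bar\alpha_i]$, at the entry and exit of the zone of leg $i$;
\item the mixer strengths $a_1,\dots,a_{R_0-1}\in[-\bar a,\bar a]$;
\item even, mean-free functions $\hat\zeta_m$ $(m\le0)$ in the unit ball of $H^1$, with the $L^2$ topology.
\end{itemize}
They range over a compact convex set in the product topology. We define a map of this set into itself.

\emph{Step 1: passages.} Apply Lemma \ref{pass} with $(h_i,\ell_{i+1},\alpha_i')$ on each leg. This gives $F_i$, $E_{i+1}$ and a factor $\Lambda_i'$. The parts $F_i^c$, $F_i^-$, $E_{i+1}^c$, $E_{i+1}^+$ have norm at most $C\eta\le\mu$. Form $Y$ from $h_\circ$, and put $F_\circ=Y-c_{\kappa_\circ}$.

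\emph{Step 2: the first leg.} Let $\zeta_0=\delta_0^2e^{3C_*L}\hat\zeta_0$. Let $\Theta$ be the state at the end of passage 1 of the solution starting from $\delta_0Y+\zeta_0$. Write $\Theta=\alpha_0(c_{\kappa_0}+E_0)$. By \eqref{meanflow},
\[
0<|\alpha_0|\le C\delta^2e^{-R_0^2T_2}\le\bar\alpha_0 .
\]
For large $K_A$ and small $\iota_A$, the modes of $X_0^-$ are exactly $(0,l)$ with $0<|l|<R_0$. Therefore \eqref{meanflow} also gives $\|E_0^c\|_X+\|E_0^+\|_X\le Ce^{-T_2}\le\mu$.

\emph{Step 3: zones.} Apply Proposition \ref{zone} with $\varepsilon=\mu$ in zones II and III, using the data $E_i^c,E_i^+,F_i^c,F_i^-,\alpha_i$. Lemma \ref{return} then gives $E_\circ$ and $\Lambda_*$. Next apply the proposition with $\varepsilon=C\mu$ in zone I. There the carrier $\kappa_\circ$ receives the data $E_\circ$, $F_\circ^c$ and $\alpha=0$; note that $X^-_{\kappa_\circ}=\{0\}$.

We now have a periodic $\phi$, factors $\Lambda_i$ and $\Lambda_\circ$, and outputs $\hat E_i^-$, $\hat F_i^+$, $\hat F_\circ^+$ of norm at most $C\mu\le\frac12$. Let $\cP$ be the period map of \eqref{eq}, starting at the exit of zone I. Put
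\[
\Lambda=\Lambda_*\Lambda_\circ,\qquad\delta_m=\delta_0\Lambda^m,\qquad\zeta_m=\delta_m^2e^{3C_*L}\hat\zeta_m\qquad(m\le0).
\]

\emph{Step 4: the new unknowns.} We set
\begin{gather*}
h_i\leftarrow h_i-F_i^++\hat F_i^+,\qquad\ell_i\leftarrow\ell_i-E_i^-+\hat E_i^-,\qquad h_\circ\leftarrow h_\circ-F_\circ^++\hat F_\circ^+,\\
\alpha_i'\leftarrow\Lambda_i\alpha_i,\qquad\alpha_{i+1}\leftarrow\Lambda_i'\alpha_i',\\
a_l\leftarrow a_l+\beta_l^{-1}\delta^{-2}e^{l^2T_2}\big(\Theta-\alpha_0\hat E_0^-\big)_{(0,l)}\qquad(1\le l<R_0),\\
\delta_{m+1}^2e^{3C_*L}\hat\zeta_{m+1}\leftarrow\cP(\delta_mY+\zeta_m)-\delta_mD\cP(0)Y\qquad(m\le-1).
\end{gather*}
The new $h_i,\ell_i,h_\circ$ have norm at most $C\eta+\frac12\le1$. The new amplitudes obey their bounds by \eqref{abar}. By \eqref{meanflow}, the new $a_l$ are at most $\bar a/4+Ce^{-T_2}\le\bar a$ in absolute value.

For the last line, the part of the period after $t_1$ satisfies \eqref{Q} with constants independent of $L$. So by \eqref{dev} and Lemma \ref{return}, the right-hand side has $H^1$ norm at most
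\[
C\big(e^{\Omega L}\|\zeta_m\|+\delta_m^2e^{2\omega L}\big)\le C\delta_{m+1}^2\big(e^{(\Omega-2\omega+5C_*)L}+e^{2C_*L}\big)\le\delta_{m+1}^2e^{3C_*L},
\]
where we used \eqref{margin}. Every operation above is continuous. Hence the map has a fixed point.

\emph{Step 5: the solution.} At the fixed point, $\hat F_\circ^+=F_\circ^+$, and so $D\cP(0)Y=\Lambda Y$. The states $\delta_mY+\zeta_m$, $m\le0$, therefore form an orbit of $\cP$. It tends to zero exponentially as $m\to-\infty$, since $|\Lambda|>1$.

From $\delta_0Y+\zeta_0$ the solution proceeds to $\Theta=\alpha_0(c_{\kappa_0}+E_0)$, and $E_0^-=\hat E_0^-$ by the equation for the $a_l$. Likewise $F_i^+=\hat F_i^+$ and $E_i^-=\hat E_i^-$ on every later leg, and the amplitudes agree. So the solutions in the zones and passages, multiplied by $\alpha_i$ and $\alpha_i'$ respectively, join into one solution $\theta$ of \eqref{eq} on $\R$.

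Place $t=0$ at the entry of leg $0$. After $j$ periods,
\[
\theta=\alpha_{3j}(c_{\kappa_j}+E_{3j}),\qquad0<|\alpha_{3j}|\le\bar\alpha_{3j}\le\exp\Big(-\frac12\sum_{l<j}R_l^2\Big).
\]
This gives the decay $e^{-ct^3}$. By forward uniqueness, $\theta$ never vanishes. The corresponding velocity has norm at least $c|\alpha_{3j}|/R_j$. For fixed $k$ and large $j$, its $k$-th coefficient is $O(|\alpha_{3j}|R_j^{-1-s/2})$. This gives \eqref{weak}.

Finally, the period is $(1+C_*)L$ plus a constant, and $L$ can be any sufficiently large real number. So for large $Q_0$ we can make the period equal to $\nu Q_0^2T$. The rescaling $u\mapsto\nu Q_0\,u(Q_0x,Q_0y,\nu Q_0^2t)$ then yields viscosity $\nu$ and period $T$.
\end{proof}

\begin{corollary}\label{noIM}
Let $f$ be the force of Theorem \ref{main}, and let $\cA$ be the attractor of the period map.
\begin{enumerate}
\item No bounded linear operator of finite rank on $H$ is bi-Lipschitz on a neighborhood of $u(0)$ in $\cA$. In particular, \eqref{NSE} has no inertial manifold.
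\item No injective H\"older continuous map $\Psi:\cA\to\R^d$ conjugates the period map to the time-$T$ map of an ordinary differential equation with a Lipschitz right-hand side.
\end{enumerate}
\end{corollary}

\begin{proof}
Both $u$ and $v$ are bounded on $\R$, so $u(0)$ and all the $v(jT)$ lie in $\cA$. An operator of finite rank maps the unit vectors in \eqref{weak} to a sequence that tends to zero, so it is not bi-Lipschitz near $u(0)$. If $\cA$ lay in a Lipschitz graph over a finite-dimensional subspace near $u(0)$, the projection onto that subspace would be bi-Lipschitz there. This proves (1).

In (2), injectivity and Gr\"onwall's inequality would give $|\Psi(v(jT))-\Psi(u(0))|\ge ce^{-Cj}$. H\"older continuity bounds the same quantity by $Ce^{-cj^3}$, a contradiction.
\end{proof}

\begin{corollary}\label{nudgecor}
Let $I_h$ be the projection onto the Fourier modes $|k|\le1/h$, or averaging over the cells of a uniform square grid. There are a time-periodic force of class $C^n$, a periodic reference solution $u$, and a function $v$ that solves \eqref{nudge} for all $\gamma,\mu,\beta$, such that
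\[
0<\|v(t)-u(t)\|\le Ce^{-ct^3}\qquad\text{for all }t\ge0 .
\]
\end{corollary}

\begin{proof}
In Theorem \ref{main}, take $Q_0$ larger than $1/h$ in the first case, and a multiple of the number of cells per side in the second. Then $I_h(u-v)=0$ for all time, so $v$ solves \eqref{nudge}.
\end{proof}

\begin{remark}
The feedback is inactive in Corollary \ref{nudgecor}. The acceleration comes from the reference flow, which keeps moving the unobserved error to smaller scales. So the corollary does not improve the algorithm of \cite{CLT}. It shows that no exponential lower bound on the error can hold for all periodically forced flows.
\end{remark}

\section{Conclusion}\label{secEnd}
\noindent
We have shown that the period map of the 2D Navier--Stokes equations can have an attractor on which two orbits merge super-exponentially. Finitely many modes still determine such a flow asymptotically, and nudging still recovers it. Yet its small scales are not a Lipschitz function of finitely many modes, and it has no inertial manifold. Any construction of inertial manifolds on the torus for all steady forces must therefore use an argument that fails for periodic ones. Our pulses are compactly supported in time, which the time analyticity of steadily forced flows forbids, so the steady case needs a further idea.

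\section{Appendix}

\subsection{Proof of Lemma \ref{shear}}
The proof is a WKB construction. All small quantities below are small because $C_0$ is large.

\emph{The phase.} Consider first one term $U^i=U_i(t)\sin(n_iy)$, supported in the time interval $I_i$. We use the Banach algebra norm
\[
\|g\|_*=\sum_le^{2|l|}\sup_te^{M\operatorname{dist}(t,I_i)/2}|g_l(t)| .
\]
Let $\Pi$ be the projection onto $0<|l|\le M$. We solve
\[
\partial_t\Phi^i-\Phi^i_{yy}-2iM\Phi^i_y=\Pi\big((\Phi^i_y)^2-irU^i\big)
\]
on $\T\times\R$, with $\Phi^i=\Pi\Phi^i$. On these frequencies $|l^2+2Ml|\ge M|l|$, so the inverse of the left-hand side gains a factor $2/(M|l|)$. A contraction gives a solution with real Fourier coefficients and $\|\Phi^i_y\|_*\le4r\|U^i\|_*/M$. Let $q_i$ be minus the mean of $(\Phi_y^i)^2$.

Take cutoffs $\psi_i(t)$ equal to $1$ within distance $1$ of $I_i$ and to $0$ beyond distance $2$. Put $\Phi=\sum\psi_i\Phi^i$ and $q=\sum\psi_iq_i$. Then
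\[
(\partial_t-\partial_y^2+irU)e^{iMy+\Phi}=(M^2+q+\epsilon)e^{iMy+\Phi},
\]
where
\[
\epsilon=\sum_i\Big(\psi_i'\Phi^i+(\psi_i-\psi_i^2)(\Phi^i_y)^2-\psi_i\Pi_{>M}(\Phi_y^i)^2\Big).
\]
In the norm $\|g\|_1=\sum_le^{|l|}\sup_t|g_l|$ we have
\[
\|\Phi\|_1\le\|\Phi_y\|_1\le\frac{4rA}M,\qquad\|\epsilon\|_1\le CM^2e^{-M/2},\qquad\|U_{yy}\|_1\le A .
\]
The reflection $y\mapsto\pi/n_i-y$ preserves $U^i$. Applying it to each $\Phi^i$ gives a phase for $e^{-iMy}$ with the same $q$.

For $U=U_1(t)\sin y$, the first iterate of the contraction gives
\[
\Phi_y=\frac{rU_1(t)}{2M}\sin y+O\Big(\frac{ra}M\Big(\frac1M+\frac{ra}{M^2}\Big)\Big).
\]
Where $U_1=a$, it follows that $q=-\dfrac{a^2r^2}{8M^2}\big(1+O(C_0^{-1})\big)$, as claimed.

\emph{Sources near $\pm M$.} Let $F\in W$ have frequencies within $M/4$ of $M$. We have
\[
\cD_\pm(e^{iMy+\Phi}g)=e^{iMy+\Phi}(D_0+\mathcal E)g,
\]
where, with $\mathcal Z=\partial_y+iM+\Phi_y$,
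\[
D_0=\partial_t-\partial_y^2-2iM\partial_y\mp\tfrac14,\qquad\mathcal E=-2\Phi_y\partial_y+\epsilon+irU_{yy}(r-\mathcal Z)^{-1}(r+\mathcal Z)^{-1}.
\]
We use the norm $\|g\|_\sharp=\sum_le^{(|l|-M/4)_+}\sup_t|g_l|$, in which $\|\cdot\|_1$ bounds multiplication operators. Since $\|\Phi_y\|_1\le r/2$, a Neumann series bounds $(r\pm\mathcal Z)^{-1}$ by $2/r$. On functions with frequencies $|l|\le M/2$ it gives the bound $4/M$. On such functions $D_0^{-1}$ has norm at most $4$, and $\partial_yD_0^{-1}$ has norm at most $1/M$. Therefore
\[
\|\mathcal Eg\|_\sharp\le\Big(\frac{8rA}{M^2}+4\|\epsilon\|_1+\frac{32A}M\Big)\|D_0g\|_\sharp\le\frac12\|D_0g\|_\sharp .
\]
Put $\tilde F=e^{-iMy-\Phi}F$, so that $\|\tilde F\|_\sharp\le e^{\|\Phi\|_1}\|F\|_W$. Solve $(D_0+\Pi_{\le M/2}\mathcal E)g=\Pi_{\le M/2}\tilde F$. The approximate solution $e^{iMy+\Phi}g$ has norm at most $8e^{2\|\Phi\|_1}\|F\|_W$. Its residual is $e^{iMy+\Phi}\Pi_{>M/2}(\mathcal Eg-\tilde F)$, of norm at most
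\[
2e^{2\|\Phi\|_1-M/4}\|F\|_W\le\tfrac12\|F\|_W .
\]
Sources near $-M$ are treated in the same way with the reflected phase.

\emph{Other sources.} On the remaining frequencies $|n^2-M^2|\ge M^2/4$. There we invert only the diagonal part $\partial_t+n^2-M^2\mp\frac14$. The residual has norm at most $CrAM^{-2}\|F\|_W\le\frac12\|F\|_W$.

Together these give an approximate right inverse with error at most $\frac12$. A Neumann series corrects it. Since $2\|\Phi\|_1\le\sqrt{Ar}$, the stated bound follows. Each step is continuous in the $U_i$. \qed

\subsection{Proof of Lemma \ref{kolm}}
By the energy inequality, the $L^2$ norm of the linearized velocity grows at rate at most $\frac12\sup|U_y|=\Omega$. Parabolic smoothing over a unit time transfers this bound to the vorticity.

Put $k_n=(3R_0,Nn)$ and $b_n=1-N^2/|k_n|^2$. Then $b_0=-\frac{16}9$, $b_{\pm1}=\frac9{34}$, $b_{\pm2}=\frac{84}{109}$, and $\frac9{34}\le b_n<1$ for $n\ne0$. By \eqref{J}, the coefficients $\theta_n=\theta_{k_n}$ satisfy
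\[
\theta_n'=-|k_n|^2\theta_n+0.6\,\Omega\,\chi_L(t)\,(b_{n+1}\theta_{n+1}-b_{n-1}\theta_{n-1}).
\]

\emph{An eigenvalue.} For $\chi_L=1$ we use the continued fraction of Meshalkin and Sinai \cite{MS}. Let $\omega>0$ and $d_n=(\omega+|k_n|^2)/(0.6\,\Omega b_n)$. Define positive numbers $t_n$, $n\ge1$, by the convergent continued fraction $t_n=1/(d_n+t_{n+1})$. Set
\[
y_0=1,\qquad y_n=-t_ny_{n-1},\qquad y_{-n}=(-1)^ny_n .
\]
Then $\hat\theta_n=y_n/b_n$ is an eigenvector with eigenvalue $\omega$ precisely when $|d_0|=2t_1$.

At $\omega=0.51\,\Omega$ we have $d_n\to0.85/b_n$ as $A_0\to\infty$, uniformly in $R_0$. In this limit
\[
|d_0|<0.479,\qquad2t_1\ge\frac2{d_1+1/d_2}>0.485 .
\]
For large $\omega$ the inequality between $|d_0|$ and $2t_1$ is reversed. So for large $A_0$ there is an eigenvalue $\omega>0.51\,\Omega$, and $\omega\le\Omega$ by the energy inequality.

\emph{An invariant cone.} The form $\mathcal Q(\theta)=-\sum_nb_n\theta_n^2$ satisfies, for any $\chi_L$,
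\[
\mathcal Q'+2|k_0|^2\mathcal Q=2\sum_{n\ne0}b_n\big(|k_n|^2-|k_0|^2\big)\theta_n^2\ge0 .
\]
Hence the open cone $\{\mathcal Q>0,\ \theta_0>0\}$ is forward invariant, and $\|\theta\|\le C\theta_0$ on it. The same identity shows that the eigenvector, normalized by $\hat\theta_0>0$, lies in this cone. So does $\theta^*$.

At the end of the first ramp, both $\theta^*-c\hat\theta$ and $\hat\theta-c\theta^*$ lie in the cone for some small $c>0$. Invariance gives $\theta_0^*\simeq e^{\omega t}$ while $\chi_L=1$. On each ramp $\theta_0^*$ changes by a bounded factor, because $|(\theta_0^*)'|\le C\theta_0^*$ in the cone. \qed

\end{document}
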